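\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand\RR{\mathbb{R}}
\newcommand\CP{\mathbb{CP}}
\newcommand\eps{\varepsilon}
\newcommand\sE{\mathcal{E}}
\newcommand\sH{\mathcal{H}}
\newcommand\sJ{\mathcal{J}}
\newcommand\sP{\mathcal{P}}
\newcommand\sQ{\mathcal{Q}}
\newcommand\tr{\operatorname{tr}}
\newcommand\dv{\operatorname{div}}
\newcommand\Ric{\operatorname{Ric}}
\newcommand\Scal{\operatorname{Scal}}
\newcommand\Vol{\operatorname{Vol}}
\newcommand\AVR{\operatorname{AVR}}
\newcommand\ip[2]{\langle #1,#2\rangle}

\begin{document}
\title[Einstein Four-Manifolds and the Ricci-Flat Gap]
{Einstein Four-Manifolds of Large Volume and the Ricci-Flat Gap in Dimension Five}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
\label{sec:Intro}
In this article we identify the three positive Einstein four-manifolds of largest volume, and we deduce the optimal constant in Anderson's gap theorem for Ricci-flat five-manifolds. Both results rest on a conformally invariant lower bound for the Weyl energy in terms of the number of harmonic two-forms.

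\subsection{Statement of results}
All manifolds are smooth and connected. The asymptotic volume ratio of a complete Ricci-flat $n$-manifold $X$ is
$$
\AVR(X)=\lim_{r\to\infty}\frac{\Vol B(x,r)}{\Vol B_{\RR^n}(0,r)}\in[0,1].
$$
Anderson \cite{Anderson} showed that $X$ is Euclidean as soon as $\AVR(X)$ exceeds a constant less than one, depending only on $n$. We find the best such constant for $n=5$.

\begin{thm}
\label{thm:Gap}
Let $X$ be a complete Ricci-flat five-manifold which is not isometric to $\RR^5$. Then
$$
\AVR(X)\leq\frac23.
$$
If equality holds, then every tangent cone of $X$ at infinity is the cone over the product Einstein metric on $S^2\times S^2$.
\end{thm}

The bound is attained, because B\"ohm's complete Ricci-flat metric on $\RR^3\times S^2$ is asymptotic to this cone \cite{Bohm1}, \cite{Bohm2}. We obtain Theorem \ref{thm:Gap} from a classification of the possible cross-sections.

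\begin{thm}
\label{thm:Einstein}
Let $(M,g)$ be a closed four-manifold with $\Ric_g=3g$ and $\Vol(M,g)\geq\frac23\Vol(S^4)$. Then $(M,g)$ is the round $S^4$, the Fubini--Study $\CP^2$, or the product of two round two-spheres of equal radius.
\end{thm}

The volume ratios of these three spaces are $1$, $3/4$, and $2/3$. The difficult part of Theorem \ref{thm:Einstein} is to control the topology, and this part does not use the Einstein equation. For a closed Riemannian four-manifold $(M,g)$, let $Y(g)$ be the Yamabe constant of its conformal class and let
\begin{equation}
\label{eq:Sigma}
\sigma(g)=\int_M\left(\frac{1}{24}\Scal^2-\frac12|\Ric^\circ|^2\right),
\end{equation}
where $\circ$ denotes the trace-free part. This conformal invariant is a multiple of the total $Q$-curvature. It equals $6\Vol(M,g)$ when $\Ric_g=3g$.

\begin{thm}
\label{thm:Conformal}
Let $(M,g)$ be a closed four-manifold with $Y(g)>0$ and $\sigma(g)\geq 32\pi^2/3$. Then either $M$ is homeomorphic to $S^4$ or $\CP^2$, or $(M,g)$ is conformal to the product of two round two-spheres of equal radius.
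\end{thm}

Our main estimate is the following. We regard the self-dual Weyl curvature $W^+$ as an endomorphism of $\Lambda^+$ and use the Hilbert--Schmidt norm.

\begin{thm}
\label{thm:Main}
Let $(M,g)$ be a closed, oriented four-manifold with $Y(g)>0$, and let $N=b^+(M)$. Then
\begin{equation}
\label{eq:Main}
\int_M|W^+|^2\geq\left(\frac34N+\frac{9}{40}\sqrt N\right)\sigma(g).
\end{equation}
\end{thm}

\subsection{Relation to earlier work}
Anderson's constant comes from a compactness argument and is not explicit. See \cite{HondaMondino} for a discussion of the problem of making it sharp. In dimension four the best value is $1/2$: a Ricci-flat four-manifold with Euclidean volume growth is asymptotic to a quotient $\RR^4/\Gamma$ \cite{CheegerNaber}, and the Eguchi--Hanson metric has $|\Gamma|=2$. This argument relies on the fact that Einstein three-manifolds have constant curvature. There is no classification of positive Einstein four-manifolds, and as far as we know the best constant had not been found in any dimension above four.

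Gursky \cite{GurskyWeyl} proved that $\int|W^+|^2\geq\sigma(g)$ when $Y(g)>0$ and $b^+\geq1$. Gursky and LeBrun \cite{GurskyLeBrun} proved the same inequality for positive Einstein metrics with $W^+\not\equiv0$. These results give Theorems \ref{thm:Einstein} and \ref{thm:Conformal} when $\min(b^+,b^-)\leq1$. They do not suffice otherwise, since the Gauss--Bonnet formula allows the Weyl energy to grow with the Euler characteristic. The conformal sphere and gap theorems of \cite{CGYSphere}, \cite{CGZ} assume an upper bound on that energy. Gursky, Kelleher, and Streets \cite{GKS} bound $b^+$ in terms of $Y(g)^{-2}\int|W^+|^2$, but their constant is too weak to compete with the Gauss--Bonnet formula. The coefficient $3/4$ in \eqref{eq:Main} is exactly the one needed to reach $S^2\times S^2$.

The work closest to ours is that of Yan \cite{Yan}, who proved a lower bound for the Weyl energy of a Ricci-flat ALE four-manifold which is linear in the number of $L^2$ harmonic two-forms. We use his matrix potential and his existence theorem for it. The plan of combining a Weitzenb\"ock formula, an integral identity which counts the forms, and additional weighted divergences is also due to him. To close his estimate he uses a Codazzi identity for the Ricci-flat metric. We work in an arbitrary conformal class of positive Yamabe constant, with weights which depend only on the Gram matrix of the forms. For a pair of harmonic forms on a pinched Einstein manifold, the trace-free part of a normalized Gram matrix appears in a refined Kato inequality of Fu and Lu \cite{FuLu}.

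\subsection{Main ideas in the proof}
The covariant derivative of a self-dual two-form $\omega$ can be written as a triple of tangent vectors, and $\omega$ is harmonic precisely when the three vectors add up to zero. This gives the refined Kato inequality $|\nabla|\omega||^2\leq\frac23|\nabla\omega|^2$ of Seaman \cite{Seaman}; see \cite[\S 3]{Feehan} for the same mechanism for Dirac operators and \cite{CGH} for the general theory. One then has a differential inequality for $|\omega|^{1/2}$, from which Gursky's estimate follows.

To make $N$ forms contribute separately, we measure them with a variable inner product $h$ on $\RR^N$, which serves as a matrix-valued conformal factor. A Gauss--Bonnet inequality for $h$ produces $N$ copies of $\sigma(g)$, together with a positive term measuring the failure of the derivatives of $h$ to commute. The same commutators enter the Kato inequality as an error. The positive term absorbs this error, but with constant weights the resulting coefficient of $N$ is only about $0.726$.

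We gain the remainder by inserting endomorphisms of $\Lambda^+$ as weights in the Bochner identities. If the weights are affine functions of the normalized Gram matrix, then the terms involving their derivatives are quadratic in the two quantities which the Kato inequality already controls. The proof thereby reduces to an elementary inequality in two real variables.

\subsection{Outline of the article}
In \S\ref{sec:Prelim} we collect known results and choose the matrix potential and the conformal metric. The Gauss--Bonnet inequality is proved in \S\ref{sec:GB}, and the weighted Bochner identities in \S\ref{sec:Bochner}. In \S\ref{sec:Kato} we establish the pointwise inequalities and prove Theorem \ref{thm:Main}. The other three theorems are derived in \S\ref{sec:Gaps}.

\section{Curvature integrals and the matrix potential}
\label{sec:Prelim}

\subsection{Curvature integrals on four-manifolds}
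We write $\Delta=\dv\nabla$, and we set
$$
J=\tfrac16\Scal,\qquad P=\tfrac12(\Ric-Jg).
$$
Then $\tr P=J$ and $\dv P=dJ$, and \eqref{eq:Sigma} reads
\begin{equation}
\label{eq:SigmaJ}
\sigma(g)=2\int_M\left(J^2-|P|^2\right)\leq\frac32\int_MJ^2.
\end{equation}
If $M$ is oriented and $b_1(M)=0$, the Gauss--Bonnet and signature formulas combine to give
\begin{equation}
\label{eq:Topology}
2\int_M|W^+|^2+\sigma(g)=4\pi^2\left(4+5b^+-b^-\right).
\end{equation}
We shall use the following facts.

\begin{thm}
\label{thm:Known}
Let $(M,g)$ be a closed four-manifold with $Y(g)>0$.
\begin{enumerate}
\item \cite{GurskyEigen} One has $\sigma(g)\leq16\pi^2$.
\item \cite{CGYRicci} If $\sigma(g)>0$, then some conformal metric has positive Ricci curvature.
\item \cite{GurskyWeyl} If $M$ is oriented and $b^+\geq1$, then $\int|W^+|^2\geq\sigma(g)$. Equality holds only if $g$ is conformal to a K\"ahler--Einstein metric compatible with the orientation.
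\item \cite[Theorem 1]{GurskyLeBrun} If $M$ is oriented, $g$ is Einstein, and $W^+\not\equiv0$, then $\int|W^+|^2\geq\sigma(g)$.
\item (Hitchin, see \cite[Theorem 13.30]{Besse}) If $M$ is oriented, $g$ is Einstein, and $W^+\equiv0$, then $(M,g)$ is homothetic to the round $S^4$ or the Fubini--Study $\CP^2$.
\end{enumerate}
\end{thm}

\subsection{Metrics on a trivial bundle}
Let $\sH=M\times\RR^N$, and let $h$ be a metric on $\sH$, viewed as a positive definite symmetric matrix function. The one-form $A=\frac12h^{-1}dh$ takes values in the $h$-symmetric endomorphisms, and the connection $\nabla=d+A$ preserves $h$. We couple $\nabla$ with the Levi-Civita connection and take all norms using $g$ and $h$. The indices $i,j,l$ refer to an orthonormal frame $\{e_i\}$ of $TM$ and are summed when repeated.

Since $\nabla-A$ is flat, both the skew and the symmetric parts of its curvature vanish. If $F$ is the curvature of $\nabla$ on $\sH$, this says that
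\begin{equation}
\label{eq:Flat}
F_{ij}=-[A_i,A_j],\qquad \nabla_iA_j=\nabla_jA_i.
\end{equation}
We put $A^2=A_iA_i$ and
$$
\kappa=\sum_{i,j}\big|[A_i,A_j]\big|^2,\qquad
\sJ=J-\nabla_iA_i-A^2.
$$
Because $\nabla_iA_i=\frac12h^{-1}\Delta h-2A^2$, where $\Delta$ acts on the entries of $h$, we have
\begin{equation}
\label{eq:JH}
-2h\sJ=\Delta h-\tfrac12(\partial_ih)h^{-1}(\partial_ih)-2Jh.
\end{equation}

Suppose that $\hat g=e^{2\varphi}g$ and $\hat h=e^{-2\varphi}h$. Then $\hat A=A-d\varphi$, and
\begin{equation}
\label{eq:Covariance}
\begin{aligned}
e^{2\varphi}\hat{\sJ}
&=\left(J-\Delta\varphi-|d\varphi|^2\right)
-\left(\nabla_iA_i-\Delta\varphi+2\varphi_i(A_i-\varphi_i)\right)\\
&\quad-(A_i-\varphi_i)(A_i-\varphi_i)\\
&=\sJ.
\end{aligned}
\end{equation}

\subsection{The matrix potential of a space of harmonic forms}
We need the following existence result, which we state only for smooth data on a manifold.

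\begin{lem}
\label{lem:Yan}
\cite[Lemma 2.2]{Yan}
Let $(M,g)$ be closed, let $a_0$ be a smooth positive function, and let $G$ be a smooth function with values in the positive semidefinite symmetric $N\times N$ matrices. If $\int_MG$ is positive definite, then the equation
$$
\Delta h-\tfrac12(\partial_ih)h^{-1}(\partial_ih)-a_0h=-G
$$
has a positive definite symmetric solution $h$.
\end{lem}

The solution in \cite{Yan} is of class $C^{3,\alpha}$, so it is smooth by elliptic regularity.

Now let $M$ be oriented, with $Y(g)>0$ and $N=b^+\geq1$. Choose a basis $\omega_1,\dots,\omega_N$ of the self-dual harmonic two-forms, a space which depends only on the conformal class. For $f\in\RR^N$ put $\omega_f=\sum_\alpha f^\alpha\omega_\alpha$. Let $\theta_1,\theta_2,\theta_3$ be a local orthonormal frame of $\Lambda^+$. Given $h$, define a section $\Phi=\sum_a\theta_a\otimes\Phi_a$ of $\Lambda^+\otimes\sH$, an endomorphism $S$ of $\Lambda^+$, and a function $s$ by
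\begin{equation}
\label{eq:Phi}
\ip{\Phi_a}{f}_h=\ip{\omega_f}{\theta_a},\qquad
S_{ab}=\ip{\Phi_a}{\Phi_b}_h,\qquad s=\tr S.
\end{equation}
We fix the constant $k=5/6$.

\begin{lem}
\label{lem:Gauge}
There are a metric in the conformal class of $g$, a metric $h$ on $\sH$, and a constant $\lambda>0$ for which
\begin{equation}
\label{eq:Gauge}
\sJ=k\sum_a\ip{\Phi_a}{\,\cdot\,}_h\Phi_a
\qquad\text{and}\qquad J=\lambda s.
\end{equation}
\end{lem}

\begin{proof}
Start with a conformal metric for which $J>0$, and let $G_0$ be the matrix with entries $\ip{\omega_\alpha}{\omega_\beta}$. The sum in \eqref{eq:Gauge} is $h^{-1}G_0$, and its trace is $s$. Apply Lemma \ref{lem:Yan} with $a_0=2J$ and $G=2kG_0$. By \eqref{eq:JH}, the first equation in \eqref{eq:Gauge} holds.

Under the change $\hat g=u^2g$, $\hat h=u^{-2}h$, the matrix $G_0$ is multiplied by $u^{-4}$. Hence $\hat s=u^{-2}s$, and \eqref{eq:Covariance} shows that the first equation is preserved. The operator $-\Delta+J$ is positive, while $s$ is smooth, nonnegative, and not identically zero. Minimizing $\int(|du|^2+Ju^2)$ subject to $\int su^2=1$ therefore gives a smooth function $u>0$ and a constant $\lambda>0$ with $(-\Delta+J)u=\lambda su$. For this $u$ we have $\hat J=u^{-3}(-\Delta+J)u=\lambda\hat s$.
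\end{proof}

Both sides of \eqref{eq:Main} are conformally invariant, so we assume \eqref{eq:Gauge} throughout \S\ref{sec:Bochner} and \S\ref{sec:Kato}.

\section{A Gauss--Bonnet inequality for bundle metrics}
\label{sec:GB}
Let $h$ be any metric on $\sH$. Define a symmetric two-tensor with values in the symmetric endomorphisms of $\sH$ by
$$
\sP_{ij}=P_{ij}-\nabla_iA_j+\tfrac12(A_iA_j+A_jA_i)-\tfrac12\delta_{ij}A^2.
$$
When $N=1$, this is the Schouten tensor of $hg$. In general $\sP_{ii}=\sJ$. We expand $\tr(\sJ^2-\sP_{ij}\sP_{ij})$ and integrate the terms in five groups.

The terms which do not involve $A$ give $N(J^2-|P|^2)$, with integral $\frac12N\sigma(g)$.

The terms which are linear in $P$ are
$$
2(P_{ij}-J\delta_{ij})\nabla_i\tr A_j-(2P_{ij}+J\delta_{ij})\tr(A_iA_j).
$$
Since $P-Jg$ is divergence-free and $2P+Jg=\Ric$, their integral is $-\int\Ric_{ij}\tr(A_iA_j)$.

The terms which are quadratic in $\nabla A$ are $|\nabla_iA_i|^2-|\nabla A|^2$. Integrating by parts and using \eqref{eq:Flat}, we find that their integral is
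\begin{align*}
\int_M\tr\left(A_j[\nabla_i,\nabla_j]A_i\right)
&=\int_M\left(\Ric_{ij}\tr(A_iA_j)+\tr\left(F_{ij}[A_i,A_j]\right)\right)\\
&=\int_M\left(\Ric_{ij}\tr(A_iA_j)+\kappa\right).
\end{align*}

The cubic terms form a divergence:
$$
\tr\left((\nabla_iA_i)A^2\right)+2\tr\left((\nabla_iA_j)A_iA_j\right)=\nabla_i\tr(A_iA^2).
$$

Finally, the quartic terms are
$$
\tfrac12\tr(A_iA_jA_jA_i)-\tfrac12\tr(A_iA_jA_iA_j)=\tfrac14\kappa.
$$
The Ricci terms cancel when the five groups are added, so
$$
\int_M\left(\tr\sJ^2-|\sP|^2\right)=\frac12N\sigma(g)+\frac54\int_M\kappa.
$$
Since $|\sP|^2\geq\frac14\tr\sJ^2$, we arrive at the following inequality.

\begin{lem}
\label{lem:GB}
For every metric $h$ on $M\times\RR^N$,
$$
\int_M\left(\tr\sJ^2-\frac53\kappa\right)\geq\frac23N\sigma(g).
$$
\end{lem}

\section{Weighted Bochner identities for harmonic two-forms}
\label{sec:Bochner}

\subsection{The first-order equation and the commutator terms}
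Define complex structures $I_a$ by $g(I_a\,\cdot\,,\,\cdot\,)=\sqrt2\,\theta_a$, with the frame oriented so that $I_1I_2=I_3$, and write $(I_a)_{ij}=\ip{e_i}{I_ae_j}$. We identify vectors with covectors. In a formula for a quantity indexed by $c$, or under a sum over $c$ alone, the indices $a,b$ are those for which $(a,b,c)$ is a cyclic permutation of $(1,2,3)$.

An element $Z$ of $T^*M\otimes\Lambda^+\otimes\sH$ has three components $Z_a\in TM\otimes\sH$. We set
$$
DZ=\sum_aI_aZ_a,\qquad
\Gamma_c(Z)=2\ip{I_aZ_a}{I_bZ_b}=-2\ip{Z_a}{I_cZ_b},
$$
so that $\sum_c\Gamma_c(Z)=|DZ|^2-|Z|^2$. The symbol $\ip{\cdot}{\cdot}_h$ contracts only the factors in $\sH$; thus $\ip{Z_a}{\Phi_b}_h$ is a tangent vector. The two tensors of interest, and their rotated components, are
$$
X=\nabla\Phi,\qquad B=A\Phi,\qquad x_a=I_aX_a,\qquad t_a=I_aB_a.
$$
For constant $f$, differentiation of \eqref{eq:Phi} gives $\nabla\omega_f=\ip{X+B}{f}_h$. A self-dual form $\omega$ is coclosed exactly when $D\nabla\omega=0$. Therefore
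\begin{equation}
\label{eq:Dirac}
DX+DB=\sum_a(x_a+t_a)=0.
\end{equation}

\begin{lem}
\label{lem:Commutator}
Suppose that $S$ is diagonal at a point. Then, at that point and for any real numbers $C_1,C_2,C_3$,
$$
\Big|\sum_cC_c\Gamma_c(B)\Big|\leq\frac53\kappa+\frac3{20}\sum_cC_c^2S_{aa}S_{bb}.
$$
\end{lem}

\begin{proof}
We have $\Gamma_c(B)=-2\ip{\Phi_a}{K_c\Phi_b}_h$, where $K_c=(I_c)_{ij}A_iA_j$ is skew. The vectors $\Phi_a$ and $\Phi_b$ are orthogonal, so $\Gamma_c(B)^2\leq2S_{aa}S_{bb}|K_c|^2$. In a suitable tangent frame, the $K_c$ are, up to sign,
$$
[A_1,A_2]+[A_3,A_4],\quad [A_1,A_3]+[A_4,A_2],\quad [A_1,A_4]+[A_2,A_3].
$$
The mixed terms in $\sum_c|K_c|^2$ cancel by the Jacobi identity and cyclicity of the trace. Hence $\sum_c|K_c|^2=\kappa/2$. By the Cauchy--Schwarz inequality, the sum to be estimated is at most $\kappa^{1/2}(\sum_cC_c^2S_{aa}S_{bb})^{1/2}$, and the lemma follows.
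\end{proof}

\subsection{Two divergence formulas}
On $M_0=\{s>0\}$ define the trace-free endomorphism $T=s^{-1}S-\frac13$ of $\Lambda^+$, and the weights
\begin{equation}
\label{eq:Weights}
\zeta=1+\eps T,\qquad \xi=\gamma-\eta T.
\end{equation}
The constants $\gamma,\eps,\eta$ will be chosen in \S\ref{sec:Kato}. For a symmetric endomorphism field such as $\zeta$, put $(D\zeta)_c=\sum_dI_d(\nabla\zeta)_{dc}$. Consider the vector fields
\begin{gather*}
V=-\sum_{c,d}\zeta_{cd}I_d\,m_c,\qquad\text{where}\quad
m_c=\ip{X_b}{\Phi_a}_h-\ip{X_a}{\Phi_b}_h,\\
V'=\sum_{c,d}\xi_{cd}I_d^{-1}\ip{DB}{\Phi_c}_h.
\end{gather*}
They do not depend on the oriented frame of $\Lambda^+$. We compute their divergences at a point where the frames have vanishing covariant derivative and $S$ is diagonal. We denote the diagonal entries of the weights by $\zeta_c$ and $\xi_c$.

The self-dual part of the curvature of $\Lambda^+$ is described by the endomorphism $R=W^++\frac12J$. Explicitly, for a section $\omega$ of $\Lambda^+$,
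$$
\tfrac12(I_d)_{ij}[\nabla_i,\nabla_j]\omega=2R(\theta_d)\times\omega,
$$
where $\times$ is the cross product. In $\dv V$, the terms containing two derivatives of $\Phi$ reduce to curvature terms, because $I_d$ is skew. The curvature of $\Lambda^+$ contributes $-2\sum_c\zeta_cR_{cc}(s-S_{cc})$. By \eqref{eq:Flat}, the curvature of $\sH$ contributes
$$
2\sum_c\zeta_c\ip{\Phi_a}{K_c\Phi_b}_h=-\sum_c\zeta_c\Gamma_c(B).
$$
Adding the terms with only first derivatives, we get
\begin{equation}
\label{eq:DivV}
\begin{aligned}
\dv V&=\sum_c\zeta_c\left(\Gamma_c(X)-\Gamma_c(B)\right)+\sum_c\ip{(D\zeta)_c}{m_c}\\
&\quad+2\ip{W^+}{U}+J\tr U,\qquad\text{where}\quad U=\zeta(S-s).
\end{aligned}
\end{equation}

Next, the part of $\dv V'$ in which $\xi$ is not differentiated is
$$
\sum_{a,c}\xi_c(I_c^{-1}I_a)_{ij}
\left(\ip{(\nabla_iA_j)\Phi_a}{\Phi_c}_h+\ip{X_{ia}}{B_{jc}}_h+\ip{B_{ja}}{X_{ic}}_h\right).
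$$
For $a\neq c$ the map $I_c^{-1}I_a=-I_a^{-1}I_c$ is skew. Since $\nabla_iA_j$ is symmetric in $i,j$, only $a=c$ survives in the first term. By \eqref{eq:Gauge} and the definition of $\sJ$, that term contributes
$$
J\tr(\xi S)-k\tr(\xi S^2)-\sum_c\xi_c|t_c|^2.
$$
The second term contributes $\sum_c\xi_c\ip{2x_c-DX}{t_c}$, and the third contributes $\sum_c\xi_c\ip{DB}{x_c}$. Using \eqref{eq:Dirac}, we obtain
\begin{equation}
\label{eq:DivVPrime}
\begin{aligned}
\dv V'&=J\tr(\xi S)-k\tr(\xi S^2)+\sum_c\big\langle(D\xi)_c,\ip{DB}{\Phi_c}_h\big\rangle\\
&\quad-\sum_c\xi_c\left(|t_c|^2-2\ip{x_c}{t_c}-\ip{DB}{x_c+t_c}\right).
\end{aligned}
\end{equation}

Both divergences integrate to zero over $M_0$. Indeed, $|V|+|V'|=O(s^{1/2})$ and $|\nabla T|=O(s^{-1/2})$, so the divergences are bounded. Multiply the vector fields by $\psi(s^{1/2}/\epsilon)$, where $\psi$ is smooth, zero on $[0,1]$, and one on $[2,\infty)$. Since $s^{1/2}=|\Phi|$ is Lipschitz, the terms in which the cutoff is differentiated are bounded uniformly in $\epsilon$. They are supported in $\{0<s^{1/2}\leq2\epsilon\}$, whose volume tends to zero with $\epsilon$.

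Adding \eqref{eq:DivV} and \eqref{eq:DivVPrime} now gives the identity we need.

\begin{lem}
\label{lem:Bochner}
With the notation above,
$$
\int_{M_0}2\ip{W^+}{U}
=\int_{M_0}\left(-J\tr(U+\xi S)+k\tr(\xi S^2)+\sQ-\sE\right),
$$
where, in a frame which diagonalizes $S$,
\begin{align*}
\sQ&=\sum_c\zeta_c\left(\Gamma_c(B)-\Gamma_c(X)\right)
+\sum_c\xi_c\left(|t_c|^2-2\ip{x_c}{t_c}-\ip{DB}{x_c+t_c}\right),\\
\sE&=\sum_c\big\langle(DT)_c,\ \eps m_c-\eta\ip{DB}{\Phi_c}_h\big\rangle.
\end{align*}
\end{lem}

\section{A weighted Kato inequality and proof of Theorem \ref{thm:Main}}
\label{sec:Kato}
We now take the exact values
$$
\gamma=1.7,\qquad\eps=0.12,\qquad\eta=0.053.
$$
Fix a point of $M_0$ and a frame which diagonalizes $S$. Let $\tau_a$ be the eigenvalues of $T$, so that $r_a=S_{aa}/s=\frac13+\tau_a$. Put
$$
v=\frac32\sum_a\tau_a^2,\qquad d=\frac92\sum_a\tau_a^3.
$$
The $r_a$ are nonnegative with sum one, so $0\leq v\leq1$. The usual bound $|\sum\tau_a^3|\leq(\sum\tau_a^2)^{3/2}/\sqrt6$ for three numbers with sum zero gives $d\leq v^{3/2}$.

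\subsection{The gradient terms}
We solve the constraint \eqref{eq:Dirac} by writing
\begin{equation}
\label{eq:Split}
t_a=p_a+\mu,\qquad x_a=\gamma p_a+q_a-\mu,\qquad \sum_ap_a=\sum_aq_a=0,
\end{equation}
where $\mu=\frac13DB$. For a triple such as $p$ we write $|p|^2=\sum_a|p_a|^2$. The first lemma is the form of the refined Kato inequality that we need.

\begin{lem}
\label{lem:Kato}
Let $C=2.19+0.09v$, let $C'=0.1632$, and let $C_c=C-C'\tau_c$. Then
$$
\sQ\geq\sum_cC_c\Gamma_c(B)+0.4\left(|q|^2+|\mu|^2\right).
$$
\end{lem}

\begin{proof}
For triples $u,u'$ with sum zero, set
$$
(u,u')_\tau=\sum_a\tau_a\ip{u_a}{u'_a},\qquad u_\tau=\sum_a\tau_au_a.
$$
The compression of $\operatorname{diag}(\tau_a)$ to the plane orthogonal to $(1,1,1)$ has trace zero and squared norm $\frac13\sum\tau_a^2$. Its eigenvalues are therefore $\pm\sqrt v/3$, and
\begin{equation}
\label{eq:TauBounds}
|(u,u')_\tau|\leq\tfrac13\sqrt v\,|u||u'|,\qquad |u_\tau|\leq\sqrt{2v/3}\,|u|.
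\end{equation}

Let $u=\gamma p+q$. Any triple with sum zero satisfies $2\ip{u_a}{u_b}=2|u_c|^2-|u|^2$, so \eqref{eq:Split} gives
\begin{equation}
\label{eq:Gammas}
\begin{aligned}
\sum_c\Gamma_c(B)&=6|\mu|^2-|p|^2,&
\sum_c\tau_c\Gamma_c(B)&=2(p,p)_\tau-2\ip{\mu}{p_\tau},\\
\sum_c\Gamma_c(X)&=6|\mu|^2-|u|^2,&
\sum_c\tau_c\Gamma_c(X)&=2(u,u)_\tau+2\ip{\mu}{u_\tau}.
\end{aligned}
\end{equation}
Substituting \eqref{eq:Weights}, \eqref{eq:Split}, and \eqref{eq:Gammas} in the definition of $\sQ$, we find
\begin{align*}
\sQ&=|q|^2-(\gamma^2-\gamma+1)|p|^2+9\gamma|\mu|^2\\
&\quad-2\eps\left((u,u)_\tau-(p,p)_\tau+\ip{\mu}{u_\tau+p_\tau}\right)\\
&\quad-\eta\left((p,p)_\tau-2(u,p)_\tau+\ip{\mu}{p_\tau-5u_\tau}\right).
\end{align*}
We insert $u=\gamma p+q$ and the values of the constants, and use the first line of \eqref{eq:Gammas} again. This gives the identity
\begin{align*}
\sQ-\sum_cC_c\Gamma_c(B)
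&=|q|^2+(2.16-0.54v)|\mu|^2+0.09v|p|^2-0.24(q,q)_\tau\\
&\quad-0.71(p,q)_\tau-0.5769\ip{\mu}{p_\tau}+0.025\ip{\mu}{q_\tau}.
\end{align*}
Put $y=\sqrt v\,|p|$. By \eqref{eq:TauBounds} and $v\leq1$, the right-hand side is at least
$$
0.92|q|^2+1.62|\mu|^2+0.09y^2-0.24y|q|-0.48y|\mu|-0.03|q||\mu|.
$$
Now $0.24y|q|\leq0.03y^2+0.48|q|^2$ and $0.48y|\mu|\leq0.06y^2+0.96|\mu|^2$. We are left with $0.44|q|^2+0.66|\mu|^2-0.03|q||\mu|$, which is at least $0.4(|q|^2+|\mu|^2)$.
\end{proof}

Lemma \ref{lem:Kato} gives no control of $p$. It is therefore essential that $p$ drops out of both factors in $\sE$.

\begin{lem}
\label{lem:Error}
One has $\sE\leq0.4\left(|q|^2+|\mu|^2\right)$.
\end{lem}

\begin{proof}
For all $a,b$ define tangent vectors $L_{ab}=s^{-1/2}I_b^{-1}\ip{x_a}{\Phi_b}_h$, and put
$$
\ell_b=\sum_aL_{ab},\qquad n_c=L_{ab}+L_{ba}.
$$
For a triple of vectors such as $n$, we write $\bar n=\sum_cn_c$ and $n_c^\circ=n_c-\frac13\bar n$. The quaternion relations and \eqref{eq:Dirac} give
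$$
I_c^{-1}m_c=s^{1/2}n_c,\qquad I_c^{-1}\ip{DB}{\Phi_c}_h=-s^{1/2}\ell_c.
$$
Since $(\nabla S)_{ab}=\ip{X_a}{\Phi_b}_h+\ip{X_b}{\Phi_a}_h$, we also have
\begin{align*}
s^{-1/2}I_c^{-1}(DS)_c&=2L_{cc}+\sum_{a\neq c}(L_{ac}-L_{ca})=2\ell_c-\bar n+n_c,\\
s^{-1/2}\nabla s&=2\sum_cL_{cc}=2(\bar\ell-\bar n).
\end{align*}
Thus the vectors $\alpha_c=s^{1/2}I_c^{-1}(DT)_c$ satisfy
\begin{equation}
\label{eq:Alpha}
\alpha_c=2\ell_c-\bar n+n_c-2r_c(\bar\ell-\bar n),\qquad
\sE=\sum_c\ip{\alpha_c}{\eps n_c+\eta\ell_c}.
\end{equation}

By \eqref{eq:Split}, $x_a=\gamma t_a+q_a-(1+\gamma)\mu$. The term $\gamma t_a$ does not contribute to $n_c$, because $\ip{B_a}{\Phi_b}_h$ is symmetric in $a,b$. Write $\Phi_b=(sr_b)^{1/2}f_b$, with $f_b=0$ when $r_b=0$. The nonzero $f_b$ are orthonormal. Define
\begin{gather*}
q_{ab}=I_b^{-1}\ip{q_a}{f_b}_h,\qquad
w_c=\sqrt{r_b}\,q_{ab}+\sqrt{r_a}\,q_{ba},\\
z_b=-\sqrt{r_b}\,I_b^{-1}\ip{\mu}{f_b}_h.
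\end{gather*}
Then $\ell_c=3z_c$ and $n_c=w_c+2.7(\bar z-z_c)$, so \eqref{eq:Alpha} becomes
$$
\alpha_c=3.3z_c^\circ+w_c^\circ+\tau_c(4.8\bar z+2\bar w).
$$
In particular $\sum_c\alpha_c=0$, and consequently
$$
\sE=\sum_c\ip{\alpha_c}{\beta_c},\qquad\text{where}\quad
\beta_c=0.12w_c^\circ-0.165z_c^\circ.
$$

The Cauchy--Schwarz inequality gives $|\bar z|\leq|\mu|$ and $|w_c|^2\leq|q_{ab}|^2+|q_{ba}|^2$. Since $\sum_aq_{ab}=0$, we have $\bar w=-\sum_b\sqrt{r_b}\,q_{bb}$, so $|\bar w|^2\leq\sum_b|q_{bb}|^2$. Hence $|w^\circ|^2+|\bar w|^2\leq|q|^2$. The terms in $z^\circ$ cancel in the combination
$$
\tfrac1{20}\alpha_c+\beta_c=0.17w_c^\circ+\tau_c(0.24\bar z+0.1\bar w).
$$
Using $\sum\tau_c^2\leq2/3$, we deduce that
$$
\left|\tfrac1{20}\alpha+\beta\right|
\leq0.17|w^\circ|+0.09|\bar w|+0.2|\bar z|\leq0.2(|q|+|\mu|).
$$
Therefore
$$
\sE\leq5\left|\tfrac1{20}\alpha+\beta\right|^2\leq0.2(|q|+|\mu|)^2\leq0.4\left(|q|^2+|\mu|^2\right),
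$$
as claimed.
\end{proof}

\subsection{The terms of order zero}
Lemmas \ref{lem:Commutator}, \ref{lem:Kato}, and \ref{lem:Error} together yield
\begin{equation}
\label{eq:Gradient}
\sQ-\sE\geq-\frac53\kappa-\frac3{20}s^2\sum_cC_c^2r_ar_b.
\end{equation}
The last term is absorbed as follows.

\begin{lem}
\label{lem:Algebra}
One has
$$
k\tr(\xi S^2)-\frac3{20}s^2\sum_cC_c^2r_ar_b\geq k^2\tr S^2+\frac98|U^\circ|^2.
$$
\end{lem}

\begin{proof}
From $\sum\tau_a=0$ we obtain
\begin{gather*}
\sum_ar_a^2=\frac{1+2v}3,\qquad \sum_a\tau_ar_a^2=\frac{4v+2d}9,\qquad
\sum_cr_ar_b=\frac{1-v}3,\\
\sum_c\tau_cr_ar_b=-\frac{2(v-d)}9,\qquad
\sum_c\tau_c^2r_ar_b=\frac{2(v-d)}{27}.
\end{gather*}
Moreover, $s^{-1}U^\circ=(1-\frac23\eps)T+\eps(T^2)^\circ$ and $\tr T^4=\frac12|T|^4$. Hence
$$
\frac{3}{2s^2}|U^\circ|^2
=\left(1-\frac{2\eps}3\right)^2v+\frac{2\eps}3\left(1-\frac{2\eps}3\right)d+\frac{\eps^2}9v^2.
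$$
The difference of the two sides of the asserted inequality, divided by $s^2$, is therefore
\begin{equation}
\label{eq:Pi}
(1-v)\Pi_0+v\Pi_1+(v-d)\Pi_2+\frac{\eps^2}{12}v(1-v),
\end{equation}
where
\begin{align*}
\Pi_0&=\frac{k\gamma-k^2}3-\frac{C^2}{20},\\
\Pi_1&=k\gamma-k^2-\frac{2k\eta}3-\frac34\left(1-\frac\eps3\right)^2,\\
\Pi_2&=\frac{2k\eta}9+\frac\eps2\left(1-\frac{2\eps}3\right)-\frac{CC'}{15}-\frac{(C')^2}{90}.
\end{align*}
Here $k\gamma-k^2=13/18$, while $C\leq2.28$ and $C^2\leq4.7961+0.4023v$. Thus
\begin{align*}
\Pi_0&\geq0.2407-0.2399-0.0202v>-0.0202v,\\
\Pi_1&\geq0.7222-0.0295-0.6912>0,\\
\Pi_2&\geq0.0098+0.0552-0.0249-0.0003>0.039.
\end{align*}
Finally, $v-d\geq v(1-\sqrt v)\geq\frac12v(1-v)$ and $\eps^2/12=0.0012$. So \eqref{eq:Pi} is at least $(-0.0202+0.0195+0.0012)\,v(1-v)\geq0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Main}}
We may assume that $N\geq1$ and $\sigma(g)>0$, and that \eqref{eq:Gauge} holds. In particular $J\geq0$ and $\tr\sJ^2=k^2\tr S^2$. The coefficient of $J$ in Lemma \ref{lem:Bochner} is
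$$
-\tr(U+\xi S)=s\left(2-\gamma-(\eps-\eta)|T|^2\right)\geq\frac s4,
$$
since $|T|^2\leq2/3$. As $W^+$ is trace-free, we also have
$$
2\ip{W^+}{U}\leq\frac89|W^+|^2+\frac98|U^\circ|^2.
$$
We insert these two inequalities, the estimate \eqref{eq:Gradient}, and Lemma \ref{lem:Algebra} in Lemma \ref{lem:Bochner}. Outside $M_0$ both $s$ and $\sJ$ vanish and $\kappa\geq0$, so we may extend all the integrals to $M$. With Lemma \ref{lem:GB}, this gives
\begin{equation}
\label{eq:Almost}
\begin{aligned}
\frac89\int_M|W^+|^2
&\geq\int_M\left(\tr\sJ^2-\frac53\kappa\right)+\frac14\int_MJs\\
&\geq\frac23N\sigma(g)+\frac14\int_MJs.
\end{aligned}
\end{equation}

By \eqref{eq:SigmaJ}, $\int J^2\geq\frac23\sigma(g)$. By Lemma \ref{lem:GB} and $s^2\geq\tr S^2$, we have $k^2\int s^2\geq\frac23N\sigma(g)$. Since $J$ is a positive constant multiple of $s$,
$$
\int_MJs=\|J\|_{L^2}\|s\|_{L^2}\geq\frac{2}{3k}\sqrt N\sigma(g)=\frac45\sqrt N\sigma(g).
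$$
Substitution in \eqref{eq:Almost} yields \eqref{eq:Main}. \qed

\section{Volume gaps in dimensions four and five}
\label{sec:Gaps}

\subsection{Conformal classes and proof of Theorem \ref{thm:Conformal}}
\label{subsec:Conformal}
By Theorem \ref{thm:Known}(2) and Myers' theorem, $\pi_1(M)$ is finite. The universal cover has positive Yamabe constant, so Theorem \ref{thm:Known}(1) gives $|\pi_1(M)|\,\sigma(g)\leq16\pi^2$. Hence $M$ is simply connected. Orient it so that $N=b^+\leq b^-$. Then \eqref{eq:Topology} and the hypothesis $\sigma(g)\geq32\pi^2/3$ imply
$$
2\int_M|W^+|^2+\sigma(g)\leq16\pi^2(N+1)\leq\frac32(N+1)\sigma(g).
$$
That is,
\begin{equation}
\label{eq:Upper}
\int_M|W^+|^2\leq\left(\frac34N+\frac14\right)\sigma(g),
\end{equation}
and equality is possible only if $b^-=N$. Since $\frac9{40}\sqrt2>\frac14$, Theorem \ref{thm:Main} rules out $N\geq2$.

If $N=1$, then Theorem \ref{thm:Known}(3) forces equality in \eqref{eq:Upper}. So $b^-=1$, and the same reasoning applies with the opposite orientation. The conformal class therefore contains a K\"ahler--Einstein metric for each orientation. These two metrics are proportional by Obata's theorem \cite{Obata}, since $M$ is not a sphere. The two complex structures are parallel and commute, and their product splits $TM$ into two parallel plane fields. By de Rham's theorem the metric is a product of simply connected surfaces. The Einstein equation makes the factors round spheres of equal radius.

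If $N=0$, then \eqref{eq:Topology} gives $32\pi^2/3\leq4\pi^2(4-b^-)$, so $b^-\leq1$. By Freedman's theorem \cite{Freedman}, $M$ is homeomorphic to $S^4$ or $\CP^2$. \qed

\subsection{Einstein metrics and proof of Theorem \ref{thm:Einstein}}
Since $\Vol(S^4)=8\pi^2/3$, we have $\sigma(g)=6\Vol(M,g)\geq32\pi^2/3$, and \S\ref{subsec:Conformal} applies. If $N=1$, then $g$ is conformal to the product metric, and so is a constant multiple of it by Obata's theorem. If $N=0$, then \eqref{eq:Upper} gives $\int|W^+|^2<\sigma(g)$. Parts (4) and (5) of Theorem \ref{thm:Known} then show that $(M,g)$ is the round $S^4$ or the Fubini--Study $\CP^2$. \qed

\subsection{Ricci-flat five-manifolds and proof of Theorem \ref{thm:Gap}}
We use the following results on noncollapsed pointed Gromov--Hausdorff limits of complete Ricci-flat $n$-manifolds.
\begin{itemize}
\item Volumes of balls converge to their Hausdorff measures in the limit \cite{Colding}, \cite{CC2}.
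\item Tangent cones of such limits are again such limits and are metric cones. The same holds for tangent cones at infinity of a Ricci-flat manifold with $\AVR>0$ \cite{CC1}, \cite{CC2}.
\item The points with tangent cone $\RR^n$ form an open set. It is a smooth Ricci-flat manifold, and the convergence is smooth on its compact subsets \cite{Anderson}, \cite{CC2}.
\item The remaining, singular, points form a set of Hausdorff dimension at most $n-4$ \cite{CheegerNaber}.
\end{itemize}

Suppose that $\Theta=\AVR(X)\geq2/3$, and let $C(\Sigma)$ be a tangent cone of $X$ at infinity. Then $\Vol(\Sigma)=\Theta\Vol(S^4)$. By the Bishop--Gromov inequality, every ball in $X$ has at least $\Theta$ times the Euclidean volume. This property passes to $C(\Sigma)$ and to all its tangent cones.

A tangent cone of $C(\Sigma)$ at a point other than the vertex has the form $\RR\times C(\Sigma')$. It is regular away from the line $\RR\times\{0\}$, since otherwise its singular set would contain a half-plane. So $\Sigma'$ is a closed three-manifold with Einstein constant $2$, and hence $\Sigma'=S^3/\Gamma$. The volume bound gives $1/|\Gamma|\geq2/3$, so $\Gamma$ is trivial. Thus $C(\Sigma)$ is smooth away from its vertex, and $\Sigma$ is a closed four-manifold with Einstein constant $3$. By Theorem \ref{thm:Einstein}, it is $S^4$, $\CP^2$, or $S^2\times S^2$ with the standard metric.

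Smooth convergence on an annulus of the cone gives an embedded copy of $\Sigma$ in $X$, close to a large distance sphere, which bounds a compact domain. The boundary of a compact manifold has even Euler characteristic, so $\Sigma$ is not $\CP^2$. If $\Sigma=S^4$, then $\Theta=1$, and $X=\RR^5$ by the equality case of the Bishop--Gromov inequality. In the remaining case $\Sigma=S^2\times S^2$ and $\Theta=2/3$. \qed

\subsection{Remarks on the results}
The constant in Theorem \ref{thm:Gap} is optimal, but we have not shown that B\"ohm's metric is the only one which attains it. Theorem \ref{thm:Conformal} gives the sharp bound $\sigma(g)\leq32\pi^2/3$ for all conformal classes of positive Yamabe constant on closed four-manifolds with $b_2\geq2$. It does not identify the smooth structure when $b_2\leq1$.

We do not claim that the coefficient $3/4$ in Theorem \ref{thm:Main} is best possible. By \eqref{eq:Topology}, an estimate with leading term $\vartheta N\sigma(g)$ bounds $\sigma(g)$ by $8\pi^2/\vartheta$ in the limit of large $b_2$. To bound $b_2$ in this way for all Einstein four-manifolds with more than half the volume of the sphere, one would need $\vartheta\geq1$.

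\end{document}
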